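\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{assumption}{Standing Assumption}

\title{The prime orbit theorem for\\hyperbolic polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Periodic billiard orbits in a hyperbolic polygon can be counted with the Selberg trace formula if the polygon is the fundamental domain of a reflection group. We remove this restriction. First, we prove a growth theorem and a mixing theorem for hyperbolic surfaces with arbitrary cone angles. Then, we count the closed geodesics that avoid the cone points. It follows that every compact polygon in the hyperbolic plane has asymptotically $e^{T}/T$ primitive periodic billiard orbits of length at most $T$. We also find the exact asymptotics of the number of generalised diagonals.
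\smallskip

\noindent\textbf{MSC 2020 classes:} 37C83 (primary), 37C35, 37D40, 37A25, 53C22.
\end{abstract}

\section{Introduction}

A billiard trajectory in a polygon runs along geodesics, is reflected at the sides, and stops if it arrives at a vertex. Two counting problems come with every polygon. One concerns the periodic orbits. The other concerns the generalised diagonals, which are the trajectories from a vertex to a vertex. In the Euclidean plane, Masur found quadratic bounds for rational polygons, see \cite{Masur88,Masur90}, and Katok proved subexponential growth for all polygons, see \cite{Katok87}.

In the hyperbolic plane, there is a classical answer if every angle has the form $\pi/k$. Then the reflections in the sides generate a discrete group, and the work of Selberg and Huber yields about $e^{T}/T$ periodic orbits of length at most $T$, see \cite{Selberg,Huber,Hejhal}. For general angles, the unfolded copies of the polygon overlap and the group is not discrete. Margulis's counting method \cite{Margulis} does not apply as it stands either, because the vertices cut stable and unstable curves into pieces.

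Gutkin and Tabachnikov showed that the symbolic complexity of such billiards grows exponentially, see \cite{GT}, and Erlandsson, Leininger, and Sadanand studied what the itineraries reveal about the table, see \cite{ELS}. For dispersing billiards, there are a prime orbit theorem of Morita for open tables without eclipse \cite{Morita} and lower bounds for Sinai billiards \cite{Chernov,BD}. As far as we know, the asymptotic number of periodic orbits in a general hyperbolic polygon has remained undetermined, even for triangles. We determine it here.

In Section~\ref{sec:prelim}, we pass from a polygon to its double, which is a hyperbolic surface with cone points. In Section~\ref{sec:growth}, we bound the number of pieces into which the cone points cut a fan of geodesics, see Theorem~\ref{thm:growth}. In Section~\ref{sec:mixing}, we show that the geodesic flow is mixing, see Theorem~\ref{thm:mixing}.

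Section~\ref{sec:prime} contains the main results. We associate a saddle connection to every closed geodesic that comes exceptionally close to a cone point, and conclude that such passages are rare. This allows us to count closed geodesics and saddle connections on every closed hyperbolic cone surface, see Theorems~\ref{thm:prime} and~\ref{thm:saddle}. For a compact polygon $\Pi\subseteq\HH$, convex or not and with arbitrary angles, the outcome is Theorem~\ref{thm:polygon}:
\begin{itemize}
\item the number of primitive periodic orbits of length at most $T$ is asymptotic to $e^{T}/T$, and
\item the number of generalised diagonals of length at most $T$ from a vertex of angle $\alpha$ to a vertex of angle $\alpha'$ is asymptotic to $\alpha\alpha' e^{T}/(4\pi\area(\Pi))$.
\end{itemize}

\begin{remark}
If all cone angles are at least $2\pi$, the surface is locally $\mathrm{CAT}(-1)$, and Roblin's work \cite{Roblin} counts its closed geodesics. That count includes the geodesics through the cone points and does not isolate the ones we are interested in.
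\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Cone surfaces and polygons}

A \emph{cone surface} is a closed, connected, oriented surface $S$ with a finite non-empty subset $\Sigma$ and a metric of the following kind. The set $S_0=S\setminus\Sigma$ is locally isometric to $\HH$, and every $p\in\Sigma$ has a neighbourhood that is a hyperbolic cone of some angle $\theta_p>0$. The value $\theta_p=2\pi$ is allowed. A \emph{trajectory} is a unit speed geodesic in $S_0$. A \emph{saddle connection} is a geodesic segment whose ends lie in $\Sigma$ and whose interior lies in $S_0$. All of these are oriented. A path in $S_0$ can be \emph{developed} into $\HH$ by continuing a chart along it.

Fix $\rho\in(0,1]$ such that the closed $\rho$-balls around the points of $\Sigma$ are disjoint cones. Fix $b\in(0,\rho/4]$ such that the $b$-ball around any point at distance at least $\rho/2$ from $\Sigma$ is an embedded disc. The universal cover of a punctured cone develops as a covering of a punctured disc, and the apex corresponds to the centre. This has two consequences.
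\begin{itemize}
\item[(C1)] A path of length less than $\rho$ with ends in $\Sigma$ and interior in $S_0$ develops to a closed path. In particular, saddle connections have length at least $\rho$.
\item[(C2)] No trajectory stays within distance $\rho/2$ of $\Sigma$ for longer than time $\rho$. In particular, closed trajectories have length at least $b$.
\end{itemize}

A \emph{polygon} is a compact connected subsurface $\Pi\subseteq\HH$ bounded by finitely many geodesic segments. Two copies of $\Pi$, glued along the boundary, form a cone surface called the \emph{double}. A vertex of angle $\alpha$ becomes a cone point of angle $2\alpha$. Trajectories in the double project to billiard trajectories, and they change the copy at every reflection.

\subsection{The geodesic flow}

We identify the unit tangent bundle of the upper half-plane with $G=\mathrm{PSL}_2(\mathbb{R})$, the identity being the upward vector at $i$. Put
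\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
s_y=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad
u_x=\begin{pmatrix}1&0\\x&1\end{pmatrix},
\]
and let $k_\vartheta$ be the rotation about $i$ by the angle $\vartheta$. For $h\in G$, we write $h_t=a_{-t}ha_t$, and $\|h\|$ for the distance from $i$ to $h(i)$. Then
\[
(s_y)_t=s_{ye^{-t}},\qquad (u_x)_t=u_{xe^{t}},\qquad \|s_y\|\le|y|,\qquad \|u_x\|\le|x|.
\]
We normalise the Haar measure to be $\dd y\,\dd x\,\dd\tau$ in the coordinates $s_yu_xa_\tau$. It has the same form in the coordinates $a_\tau s_yu_x$, and it equals $\frac12\,\dd\vartheta\,\dd y\,\dd\tau$ in the coordinates $k_\vartheta s_ya_\tau$.

The unit tangent bundle $\Omega$ of $S_0$ is connected and locally modelled on $G$. It inherits a measure $\mu$, which is half the Liouville measure and has total mass $V=\pi\area(S)$. We denote the geodesic flow by $g_t$. Let $\mathcal{S}^{+}$ and $\mathcal{S}^{-}$ be the sets of vectors that run into $\Sigma$ in forward and in backward time. In a chart, both lie in a countable union of surfaces, because the holonomy group is countable. So the flow is defined almost everywhere, and it preserves $\mu$.

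\subsection{Shadowing}

For $v\in\Omega$, let $d(v)$ be the distance from its foot point to $\Sigma$. The exponential map gives a local isometry from the ball of radius $d(v)$ around $i$ into $S_0$ that sends the identity to $v$. If $\|h\|<d(v)$, we write $vh$ for the image of $h$. We have $(vh)h'=v(hh')$ whenever $\|h\|+\|h'\|<d(v)$, and $g_tv=va_t$ for small $t$.

\begin{lemma}\label{lem:shadow}
Let $g_tv$ be defined for $t$ in an interval containing $0$, and suppose that $\|h_t\|<d(g_tv)$ on this interval. Then $g_t(vh)$ is defined there and equals $(g_tv)h_t$.
\end{lemma}

\begin{proof}
The curve $(g_tv)h_t$ is well defined. It is an orbit of the flow since $h_ta_\tau=a_\tau h_{t+\tau}$.
\end{proof}

\begin{definition}[``unbroken'']
An \emph{$s$-arc} is a curve $y\mapsto vs_y$ in $\Omega$, and a \emph{$u$-arc} is a curve $x\mapsto vu_x$. An $s$-arc is \emph{unbroken} if it misses $\mathcal{S}^{+}$, and a $u$-arc is unbroken if it misses $\mathcal{S}^{-}$.
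\end{definition}

We also use the following version of Pesin's regular sets, compare \cite{Katok80,KS}:
\[
\Lambda_r=\bigl\{v\in\Omega\setminus(\mathcal{S}^{+}\cup\mathcal{S}^{-})\,:\,d(g_tv)\ge re^{-|t|/2}\text{ for all }t\in\mathbb{R}\bigr\}.
\]

\begin{lemma}\label{lem:measure}
There is a constant $C$ such that $\mu(\Omega\setminus\Lambda_r)\le Cr$, and such that for every $y$ the vectors $v$ that are not joined to $vs_y$ by an unbroken $s$-arc have measure at most $C|y|$. The same holds for $u$-arcs.
\end{lemma}

\begin{proof}
The set $\{d\le2\delta\}$ has measure $O(\delta^2)$. By sampling at multiples of $\delta$, we see that the vectors with $d(g_tv)\le\delta$ for some $t\in[n,n+1]$ have measure $O(\delta)$. Summing over $n\in\mathbb{Z}$ gives the first claim. By Lemma~\ref{lem:shadow}, the arc is unbroken if $d(g_tv)>|y|e^{-t}$ for all $t\ge0$, and summing over $n\ge0$ gives the second claim. The map $v\mapsto-v$ exchanges the two kinds of arcs.
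\end{proof}

\subsection{Standing assumption}

Billiard orbits with an odd number of reflections do not close up in the double after one period. We keep track of them with an involution.

\begin{assumption}
We fix a cone surface $S$ and an isometry $\sigma$ of $(S,\Sigma)$ that is either the identity or an orientation reversing involution. We put $\omega=1$ in the first case and $\omega=-1$ in the second. Unless stated otherwise, constants $C$ and implied constants depend only on $S$.
\end{assumption}

The isometry $\sigma$ acts on $\Omega$, commutes with the flow, and preserves $\mu$, $d$, and $\Lambda_r$. Moreover, $\sigma(vh)=\sigma(v)\bar h$, where $h\mapsto\bar h$ is the automorphism with $\bar s_y=s_{\omega y}$, $\bar u_x=u_{\omega x}$, and $\bar a_t=a_t$.

\section{Growth theorem}\label{sec:growth}

A fan of rays is cut in two whenever it meets a cone point. A priori, this could create pieces faster than the flow expands them. We show that a narrow fan is cut only linearly often. That such a bound controls the number of pieces is a familiar principle for dispersing billiards, see \cite[Chapter~5]{CM}.

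\subsection{Preliminaries about fans}

The directions at $p\in\Sigma$ form a circle $\Theta_p$ of length $\theta_p$. For $\vartheta\in\Theta_p$, let $\gamma_\vartheta$ be the ray in this direction, and let $\ell(\vartheta)\in[\rho,\infty]$ be the time at which it reaches $\Sigma$. An \emph{interval} $I$ of directions is an open real interval read modulo $\theta_p$, and $|I|$ is its length.

\begin{definition}[``clear'']
An interval $I$ is \emph{clear up to} $t$ if $\ell(\vartheta)>t$ for all $\vartheta\in I$.
\end{definition}

If $|I|<\pi$ and $\ell\ge t$ on $I$, the rays define a local isometry from a convex open sector of radius $t$ in $\HH$ into $S_0$. It extends continuously to the closed sector. The circular arcs in this sector have length at most $|I|e^{t}$.

\begin{lemma}\label{lem:separation}
Let $I$ be clear up to $t>0$, let $|I|<\pi$, and suppose that its endpoints satisfy $t<\ell(\vartheta_1),\ell(\vartheta_2)<\infty$. Then
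\[
(\ell(\vartheta_1)-t)+(\ell(\vartheta_2)-t)+|I|e^{t}\ge\rho .
\]
Consequently, there are only finitely many saddle connections of bounded length.
\end{lemma}

\begin{proof}
Go back along the first saddle connection to radius $t$, follow the circular arc, and go out along the second one. The developed path ends on two different rays, so it is not closed. By (C1), it has length at least $\rho$.

Given $T$, cover $\Theta_p$ by finitely many intervals with $|I|e^{T}<\rho/2$. They are clear up to $\rho/2$. A subinterval that is clear up to some $t\in[\rho/2,T]$ contains at most one direction with $\ell\le t+\rho/4$. Finiteness follows by induction in steps of $\rho/4$.
\end{proof}

\begin{lemma}\label{lem:linear}
For every $L\ge1$ there is an $\eta\in(0,\rho/2)$ with the following property. If $I$ is clear up to $t\ge0$ and $|I|e^{t+L}\le\eta$, then at most $4L/\rho+2$ directions in $I$ have $\ell\le t+L$.
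\end{lemma}

\begin{proof}
We remove these directions from $I$ one by one, in order of increasing $\ell$.
\begin{enumerate}
\item \textbf{No direction is removed from a component that is bounded by two earlier ones.} Suppose that $\vartheta_3$ is removed from the component bounded by $\vartheta_1$ and $\vartheta_2$. Write $\ell_j=\ell(\vartheta_j)$ and assume $\ell_1\le\ell_2\le\ell_3$. The open sector of radius $\ell_3$ over this component maps into $S_0$. Let $P_j$ be the point at radius $\ell_j$ on the ray $\vartheta_j$ of the closed sector. It maps to a cone point.

By strict convexity of balls, the open segments $P_1P_2$ and $P_1P_3$ lie in the open sector. So they are saddle connections that start at the same cone point and have lengths in $[\rho,L+1]$. They are not collinear. Indeed, the line $P_1P_2$ meets the closed sector only in the segment $P_1P_2$, and this segment does not contain $P_3$.

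Both $P_2$ and $P_3$ lie within distance $\eta$ of the continuation of the ray $\vartheta_1$ beyond $P_1$. Hence the two saddle connections enclose an angle that is positive and $O(\eta)$. There are only finitely many saddle connections of length at most $L+1$, so this is impossible if $\eta$ is small.

\item \textbf{Each of the two outer components is cut at most $2L/\rho+1$ times.} Let $\vartheta'$ and then $\vartheta$ be consecutive directions removed from the leftmost component. The interval between them is clear up to every time less than $\ell(\vartheta')$. By Lemma~\ref{lem:separation}, we get $\ell(\vartheta)-\ell(\vartheta')\ge\rho-\eta\ge\rho/2$. The rightmost component is treated in the same way.\qedhere
\end{enumerate}
\end{proof}

\subsection{Statement and proof of the growth theorem}

The \emph{terminal direction} of a saddle connection is the initial direction of its reverse.

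\begin{theorem}\label{thm:growth}
Let $I\subseteq\Theta_p$ and $J\subseteq\Theta_q$ be intervals.
\begin{enumerate}
\item[(a)] Let $c>0$ and $t\ge0$. The directions in $I$ with $t<\ell<\infty$ can be covered by at most $C_c(|I|e^{t}+e^{t/8})$ intervals that are clear up to $t$ and have length at most $ce^{-t}$. Here $C_c$ depends only on $S$ and $c$.
\item[(b)] For $T\ge0$, at most $C(|I|e^{T}+e^{T/8})$ saddle connections have their initial direction in $I$ and their length in $[T,T+2]$.
\item[(c)] For $T\ge10$, at most $C(|I|e^{T/2}+e^{T/16})(|J|e^{T/2}+e^{T/16})$ of these also have their terminal direction in $J$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose $L\ge1$ such that $m:=4L/\rho+3\le e^{L/8}$. Take $\eta\le c$ from Lemma~\ref{lem:linear} and put $\delta_k=\eta e^{-(k+1)L}$. We construct families of $n_k$ disjoint subintervals of $I$ that are clear up to $kL$ and have length at most $\delta_k$.

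For $k=0$, we subdivide $I$. To pass from $k$ to $k+1$, we remove the directions with $\ell\le(k+1)L$, which leaves at most $mn_k$ intervals, and subdivide again. We always subdivide at directions with $\ell=\infty$, which is possible because the others are countable. This can be done with
\[
n_0\le1+2|I|/\delta_0,\qquad n_{k+1}\le mn_k+2|I|/\delta_{k+1}.
\]
Therefore $n_k\le C_c(m^k+|I|e^{kL})$. Finally, take $k=\lfloor t/L\rfloor$ and remove the directions with $\ell\le t$.

(b) For $T\le1$, this is the finiteness in Lemma~\ref{lem:separation}. Otherwise apply (a) with $t=T-1$ and with $c$ so small that Lemma~\ref{lem:linear} with $L=3$ applies to each interval of the cover.

(c) Apply (a) to $I$ and to $J$ with $t=T/2+3$ and $c=b/4$. Let $I'$ and $J'$ be intervals of the two covers. It suffices to show that two saddle connections $\gamma,\gamma'$ from $I'$ to $J'$, with lengths in $[T,T+2]$ that differ by at most $b/4$, are equal.

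By (C2), there is a time $t_0\in[T/2,T/2+2]$ at which the central ray of $I'$ has distance at least $\rho/2$ from $\Sigma$. Let $D$ be the embedded $b$-disc around this point. The points $\gamma(t_0)$ and $\gamma'(t_0)$ are joined by a circular arc of length at most $b/4$ in the fan of $I'$. They are also joined by a path of length at most $b/2$ in the fan of $J'$. Both paths lie in $D$. Now develop $\gamma$ and $\gamma'$ from one chart on $D$. The first path shows that the developed segments have the same initial point, and the second shows that they have the same terminal point. So they coincide.
\end{proof}

\section{Mixing theorem}\label{sec:mixing}

We use Hopf's argument in the form given by Babillot \cite{Babillot} and Coud\`ene \cite{Coudene}. The difficulty is that stable curves are broken. We get across a break along unstable curves, which is the idea behind the local ergodic theorems of Sinai and Chernov \cite{SC} and Liverani and Wojtkowski \cite{LW}. In constant curvature, a matrix identity gives a short direct proof.

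\subsection{Invariant functions}

Let $H^{s}\subseteq L^2(\Omega,\mu)$ consist of the functions $\varphi$ with the following property: for every $y$, we have $\varphi(vs_y)=\varphi(v)$ for almost all $v$ that are joined to $vs_y$ by an unbroken $s$-arc. Define $H^{u}$ in the same way with $u$-arcs. Both are closed subspaces, since right translations preserve $\mu$.

\begin{lemma}\label{lem:constant}
Every $\varphi\in H^{s}\cap H^{u}$ is constant.
\end{lemma}

\begin{proof}
Let $B$ be a small open set with compact closure in a chart, regarded as a subset of $G$. For $P\in\HH$, let $Z_P$ be the surface of vectors whose forward ray passes through $P$. Then $\mathcal{S}^{+}\cap B$ lies in countably many $Z_P$, where $P$ is not a foot point of $B$. Every curve $y\mapsto vs_y$ in $G$ meets $Z_P$ at most once.
\begin{enumerate}
\item \textbf{The singular set has finite flux.} For a Borel set $A\subseteq\mathcal{S}^{+}\cap B$, define
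\[
\fl(A)=\int_G\#\{y\in[0,1)\,:\,vs_y\in A\}\,\dd v .
\]
This is a measure that vanishes on smooth curves. By invariance of the Haar measure, replacing $[0,1)$ by $[0,y)$ multiplies the integral by $y$. So the vectors whose $s$-arc of length $y$ meets $A$ have measure at most $y\fl(A)$.

Suppose that $A$ lies in finitely many $Z_P$. Let $A_y$ consist of the points of $A$ from which no other point of $A$ can be reached by an $s$-arc of length at most $y$. For small $y$, Lemma~\ref{lem:measure} gives $y\fl(A_y)\le Cy$. The sets $A_y$ increase to $A$ as $y\to0$, so $\fl(A)\le C$. Hence $\fl(\mathcal{S}^{+}\cap B)\le C$. In the same way, $\mathcal{S}^{-}\cap B$ has finite flux with respect to $u$-arcs.

\item \textbf{Most of the flux sits on disjoint compact sets.} The intersection of two different $Z_P$ lies in a curve or a pair of curves, and $\mathcal{S}^{+}\cap\mathcal{S}^{-}\cap B$ lies in countably many curves. So, given $\kappa>0$, inner regularity provides pairwise disjoint compact sets $A_1,\dots,A_n\subseteq\mathcal{S}^{+}\cap B$ and $A^{-}\subseteq\mathcal{S}^{-}\cap B$ with two properties. Each $A_j$ lies in a single $Z_P$, and the remainders of $\mathcal{S}^{+}\cap B$ and $\mathcal{S}^{-}\cap B$ have flux less than $\kappa$.

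\item \textbf{There is a detour around each $A_j$.} For small $y>0$, put $x=10y$ and $e=1-2xy$. Multiplying out shows that
\[
s_y=u_{x}\,s_{2y/e}\,u_{xe}\,s_{-y/e}\,u_{-2x}.
\]
So $v$ is joined to $vs_y$ both by the direct arc and by a detour with five legs, each of length $O(y)$.

Suppose that the direct arc contains a vector of $Z_P$. Change the chart so that this vector is the identity and $P=ie^{t}$ with $t>0$. The geodesic of a matrix $(m_{jk})$ passes through $P$ if and only if
\[
m_{21}m_{22}+e^{-2t}m_{11}m_{12}=0 .
\]
On the two $s$-legs of the detour, the diagonal entries are $1+O(y^2)$, while $m_{21}\ge9y$ and $|m_{12}|\le4y$. So these legs miss $Z_P$.

\item \textbf{The function $\varphi$ is invariant along all $s$-arcs.} Let $B'$ be open with compact closure in $B$. Discard those $v\in B'$ for which one of the three $s$-arcs above meets the remainder of $\mathcal{S}^{+}$, or one of the three $u$-arcs meets the remainder of $\mathcal{S}^{-}$. They have measure $O(\kappa y)$.

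Consider any other $v\in B'$. If the direct arc misses all $A_j$, it is unbroken. If it meets some $A_j$, then for small $y$ the detour stays away from $A^{-}$ and from the other $A_k$, and its $s$-legs miss $A_j$ by (3). So all five legs are unbroken. In both cases $\varphi(vs_y)=\varphi(v)$, apart from a null set. Since $\kappa$ is arbitrary,
\[
\mu\{v\in B'\,:\,\varphi(vs_y)\ne\varphi(v)\}=o(y)\qquad(y\to0).
\]
Now fix a small $y$ and write $s_y=(s_{y/n})^n$. On a slightly smaller set, the exceptional vectors have measure at most $n\cdot o(1/n)$, and so they form a null set.
\end{enumerate}
The map $v\mapsto-v$ gives the same conclusion for $u$-arcs. Every element of $G$ near the identity is a product of boundedly many small $s_y$ and $u_x$. So $\varphi$ is almost everywhere constant near each point, and $\Omega$ is connected.
\end{proof}

\subsection{Statement and proof of the mixing theorem}

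\begin{theorem}\label{thm:mixing}
For all $f_1,f_2\in L^2(\Omega,\mu)$,
\[
\lim_{t\to\infty}\int f_1\cdot(f_2\circ g_t)\,\dd\mu=\frac1V\int f_1\,\dd\mu\int f_2\,\dd\mu .
\]
\end{theorem}

\begin{proof}
Let $U_tf=f\circ g_t$, and let $W$ be a weak operator limit of $U_{t_n}$ with $t_n\to\infty$. It suffices to show that the range of every such $W$ consists of constants, because $W$ preserves integrals.

Under the forward flow, an unbroken $s$-arc remains an $s$-arc, and its length tends to zero. So if $f$ is continuous with compact support, the values of $U_tf$ at the two ends of the arc differ by an amount that tends to zero. Hence $Wf\in H^{s}$. By density, the range of $W$ lies in $H^{s}$. Likewise, the range of $W^{*}=\lim U_{-t_n}$ lies in $H^{u}$.

The operator $W$ commutes with every $U_t$ and therefore with $W^{*}$. So it is normal, and the ranges of $W$ and $W^{*}$ have the same closure. Now apply Lemma~\ref{lem:constant}.
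\end{proof}

\section{Prime orbit theorem}\label{sec:prime}

Margulis \cite{Margulis} counts closed geodesics by applying mixing to almost closed ones. On the sets $\Lambda_r$, almost closed trajectories can be closed up, as in Katok's closing lemma \cite{Katok80}. This gives the lower bound. For the upper bound, we must also show that closed geodesics do not concentrate outside $\Lambda_r$, and this is where the growth theorem enters.

For $\ell>0$, let $\Per_\ell$ be the set of $v\in\Omega$ with $g_\ell v=\sigma v$. It is a union of closed orbits of the flow, along which $d$ has period $\ell$. In a chart, such an orbit follows the axis of an isometry from a countable set, and $\ell$ is the translation length. So there are only countably many pairs $(\gamma,\ell)$ in which $\gamma$ is an orbit in $\Per_\ell$. For an interval $\Delta\subseteq(0,\infty)$, we define a measure $\nu_\Delta$ on $\Omega$ by
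\[
\int f\,\dd\nu_\Delta=\sum_{\ell\in\Delta}\ \sum_{\gamma\subseteq\Per_\ell}e^{-\ell}\int_\gamma f\,\dd t ,
\]
where $\int_\gamma$ runs once around the orbit.

\subsection{Near misses}

\begin{definition}[``near miss'']
A vector $z\in\Per_\ell$ is a \emph{near miss} if $d(z)<\rho/16$, if $z$ is perpendicular to the shortest path from its foot point to $\Sigma$, and if
\[
d(g_tz)\ge d(z)\,e^{-|t|/2-\rho/32}\qquad\text{for all }t\in\mathbb{R}.
\]
\end{definition}

\begin{lemma}\label{lem:nearmiss}
Let $T$ be large and $0<\delta\le\rho/16$. There are at most $C(\delta e^{T}+\delta^{-1}e^{T/8})$ pairs $(z,\ell)$ such that $\ell\in[T,T+1]$ and $z\in\Per_\ell$ is a near miss with $d(z)\le\delta$.
\end{lemma}

\begin{proof}
Let $p$ be the cone point nearest to $z$. Develop the trajectory of $z$, and use Fermi coordinates $(t,n)$ along it. The point $p$ appears as $P=(0,n_0)$, and the cone point $\sigma p$ nearest to $g_\ell z$ appears as $P'=(\ell,n_1)$, where $|n_0|=|n_1|=d(z)$.
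\begin{enumerate}
\item \textbf{The segment $PP'$ is the development of a saddle connection $c$.} The segment is the graph of the function $n(t)$ given by
\[
\tanh n(t)=\frac{\sinh(\ell-t)\tanh n_0+\sinh t\,\tanh n_1}{\sinh\ell}.
\]
In particular, $|n(t)|\le d(z)$ on $[0,\ell]$. If $T$ is large and $\rho/4\le t\le\ell-\rho/4$, then
\[
e^{-t}+e^{t-\ell}<e^{-\min(t,\ell-t)/2-\rho/32}<1 .
\]
So, by convexity of $\operatorname{artanh}$ on $[0,1)$ and by periodicity of $d$,
\[
|n(t)|\le d(z)(e^{-t}+e^{t-\ell})<d(g_tz).
\]
Hence the perpendicular from $(t,0)$ to $(t,n(t))$ lifts to $S_0$. For $0<t\le\rho/4$, this perpendicular lies in the punctured $\rho$-disc around $P$, and so it lifts to the punctured cone. The same holds near $P'$. The endpoints of the lifted perpendiculars form $c$. Its length lies in $[T,T+2]$.

\item \textbf{The initial direction of $c$ almost determines its terminal direction.} Let $\vartheta_z\in\Theta_p$ point towards the foot of $z$. The slope of $n(t)$ is $O(\delta)$ at both ends. So the initial direction of $c$ is $\vartheta=\vartheta_z\pm\pi/2+O(\delta)$, and the terminal direction is $\vartheta'=\sigma\vartheta_z\pm\pi/2+O(\delta)$. In both cases the angle involved is at most $\pi/2$. Thus
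\[
\vartheta'=\sigma\vartheta+j\pi+O(\delta)\qquad\text{with }j\in\{-1,0,1\}.
\]

\item \textbf{Each $c$ comes from boundedly many pairs $(z,\ell)$.} Let $F$ be the isometry of $\HH$ that translates the developed trajectory by $\ell$, and that preserves orientation if and only if $\sigma$ does. It maps $P$ to $P'$ and represents $\sigma$ near these points. So $F$ is determined by $c$ and by the signed angle from $\sigma\vartheta$ to $\vartheta'$ found in (2). This angle lies in $[-\pi,\pi]$, and $c$ determines it modulo $\theta_p$. Hence there are boundedly many possibilities for $F$. Finally, $\ell$ is the translation length of $F$, and $z$ is tangent to its axis at the point nearest to $P$.
\end{enumerate}
Cover the circles $\Theta_p$ by $O(\delta^{-1})$ intervals of length $\delta$. By (2) and Theorem~\ref{thm:growth}(c), each of them contains the initial directions of $O((\delta e^{T/2}+e^{T/16})^2)$ of the saddle connections $c$. Together with (3), this proves the lemma.
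\end{proof}

\begin{lemma}\label{lem:tight}
If $0<r<\rho/16$, then $\displaystyle\limsup_{T\to\infty}\nu_{[T,T+1]}(\Omega\setminus\Lambda_r)\le Cr$.
\end{lemma}

\begin{proof}
Let $v\in\Per_\ell\setminus\Lambda_r$. The function $e^{|t|/2}d(g_tv)$ attains its minimum at some $t_0$. By periodicity, $|t_0|\le\ell/2$. Put $\delta_0=d(g_{t_0}v)$. Then $\delta_0<re^{-|t_0|/2}$, and minimality gives
\[
d(g_{t_0+t}v)\ge\delta_0e^{-|t|/2}\qquad\text{for all }t .
\]
Within time $\delta_0<\rho/16$ of $t_0$, the trajectory reaches its closest approach $z$ to the nearby cone point. We have $d(z)\le\delta_0$, and so $z$ is a near miss.

Suppose that $k\le|t_0|<k+1$ for an integer $k\ge0$. Then $d(z)\le re^{-k/2}$, and $v=g_tz$ with $k-1\le|t|\le k+2$. By Lemma~\ref{lem:nearmiss},
\begin{align*}
\nu_{[T,T+1]}(\Omega\setminus\Lambda_r)
&\le Ce^{-T}\sum_{0\le k\le(T+1)/2}\bigl(re^{-k/2}e^{T}+r^{-1}e^{k/2}e^{T/8}\bigr)\\
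&\le Cr+Cr^{-1}e^{-5T/8}.\qedhere
\end{align*}
\end{proof}

\subsection{Statement and proof of the prime orbit theorem}

\begin{theorem}\label{thm:prime}
For every bounded continuous function $f$ on $\Omega$ and every $\beta\in(0,1]$,
\[
\lim_{T\to\infty}\int f\,\dd\nu_{[T,T+\beta)}=\frac{\beta}{V}\int f\,\dd\mu .
\]
\end{theorem}

\begin{proof}
We may assume that $0\le f\le1$. Write $\bar f=V^{-1}\int f\,\dd\mu$. Fix $r\in(0,\rho/16)$ and $\kappa\in(0,1)$, and let $K$ be the compact set $\{d\ge r/2\}$. Let $Q_\delta=(-\delta,\delta)^3$ and
\[
N_\delta=\{s_yu_xa_\tau\,:\,(y,x,\tau)\in Q_\delta\}.
\]
This set has Haar measure $8\delta^3$. Take any $\varepsilon<r/1000$ that is small enough for the following to hold:
\begin{itemize}
\item for $w\in K$, the map $h\mapsto wh$ is injective on $N_{4\varepsilon}$, and $|f(wh)-f(w)|\le\kappa$ there;
\item for $h\in N_\varepsilon$, we have $\mu\{w\in\Lambda_r:wh\notin\Lambda_r\}\le\kappa$.
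\end{itemize}
The second condition can be met because translations are continuous in $L^1$. Put $\varepsilon'=(1+\kappa)\varepsilon$.

\begin{enumerate}
\item \textbf{Almost closed trajectories have the expected measure.} Let $F\ge0$ be bounded, measurable, and supported in $K$, let $Y\subseteq\Omega$ be measurable, and let $\delta\le2\varepsilon$. Then
\[
\lim_{T\to\infty}\int F(w)\,\mathbf{1}[\sigma g_Tw\in Y\cap wN_\delta]\,\dd\mu
=\frac1V\int F(w)\,\mu(Y\cap wN_\delta)\,\dd\mu .
\]
To see this, take $\delta_1<\delta<\delta_2$. Cut $K$ into finitely many Borel sets $K_j$ with points $w_j$ such that $w_jN_{\delta_1}\subseteq wN_\delta\subseteq w_jN_{\delta_2}$ for $w\in K_j$. Apply Theorem~\ref{thm:mixing} on each $K_j$, and let $\delta_1,\delta_2\to\delta$.

\item \textbf{The closing equation can be solved.} For $(y,\xi,\tau)\in Q_{2\varepsilon}$, put
\[
\ell=T-\tau,\qquad x=\omega\xi e^{-\ell},\qquad h=s_{-y}u_x,
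\]
and define
\[
\Phi_T(y,\xi,\tau)=h^{-1}\,\overline{h_\ell}\,a_\tau=u_{-x}\,s_{y(1-\omega e^{-\ell})}\,u_\xi\,a_\tau .
\]
As $T\to\infty$, the map $\Phi_T$ converges in $C^1$ to the embedding $(y,\xi,\tau)\mapsto s_yu_\xi a_\tau$. So, for large $T$, it is injective on $Q_{\varepsilon'}$, and
\[
\Phi_T(Q_\varepsilon)\subseteq N_{\varepsilon'},\qquad N_\varepsilon\subseteq\Phi_T(Q_{\varepsilon'}).
\]
Moreover, for $0\le t\le T+1$ and $t_*\in\{\ell,T\}$,
\begin{equation}\label{eq:tube}
\|h_t\|=\|h_t^{-1}\|\le2\varepsilon(e^{-t}+e^{t-\ell})<r\max\bigl(e^{-t/2},e^{-|t-t_*|/2}\bigr).
\end{equation}
If $v$ runs through an orbit in $\Per_\ell$ with time parameter $t$, then the map $(t,y,\xi)\mapsto vh$ pulls $\mu$ back to $e^{-\ell}\,\dd t\,\dd y\,\dd\xi$.

\item \textbf{Upper bound on $\Lambda_r$.} Let $v\in\Per_\ell\cap\Lambda_r$ and $(y,\xi,T-\ell)\in Q_\varepsilon$, and put $w=vh$. Both $v$ and $g_\ell v=\sigma v$ lie in $\Lambda_r$. By \eqref{eq:tube} and Lemma~\ref{lem:shadow},
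\[
\sigma g_Tw=v\,\overline{h_\ell}\,a_\tau=w\,\Phi_T(y,\xi,\tau)\in wN_{\varepsilon'} .
\]
The vector $w\in K$ determines $\Phi_T(y,\xi,\tau)$. Hence it determines $(y,\xi,\tau)$, and then $\ell$ and $v$. So no $w$ arises twice, and
\[
4\varepsilon^2\int_{\Lambda_r}f\,\dd\nu_{(T-\varepsilon,T+\varepsilon)}\le\int_K(f+\kappa)\,\mathbf{1}[\sigma g_Tw\in wN_{\varepsilon'}]\,\dd\mu .
\]
By (1), we obtain
\[
\limsup_{T\to\infty}\int_{\Lambda_r}f\,\dd\nu_{(T-\varepsilon,T+\varepsilon)}\le2\varepsilon(1+\kappa)^3(\bar f+\kappa).
\]

\item \textbf{Lower bound.} Let $w\in\Lambda_r$ and $\sigma g_Tw\in\Lambda_r\cap wN_\varepsilon$. By (2), we can write $\sigma g_Tw=w\,\Phi_T(y,\xi,\tau)$ with $(y,\xi,\tau)\in Q_{\varepsilon'}$. Put $v=wh^{-1}$. By \eqref{eq:tube} and Lemma~\ref{lem:shadow}, the trajectory of $v$ is defined up to time $\ell$, and
\[
\sigma g_\ell v=(\sigma g_Tw)\,a_{-\tau}\,\overline{h_\ell}^{\,-1}=wh^{-1}=v .
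\]
So $v\in\Per_\ell$ and $w=vh$. This shows that
\[
\int_{\Lambda_r}(f-\kappa)_{+}\,\mathbf{1}[\sigma g_Tw\in\Lambda_r\cap wN_\varepsilon]\,\dd\mu\le4\varepsilon'^{\,2}\int f\,\dd\nu_{(T-\varepsilon',T+\varepsilon')} .
\]
By (1), Lemma~\ref{lem:measure}, and the choice of $\varepsilon$, the left-hand side has a limit that is at least $8\varepsilon^3(\bar f-C\kappa-Cr)$. Hence
\[
\liminf_{T\to\infty}\int f\,\dd\nu_{(T-\varepsilon',T+\varepsilon')}\ge2\varepsilon'(1+\kappa)^{-3}(\bar f-C\kappa-Cr).
\]
\end{enumerate}
The interval $[T,T+\beta)$ is covered by at most $\beta/(2\varepsilon)+2$ open intervals of length $2\varepsilon$. It contains at least $\beta/(2\varepsilon')-1$ disjoint open intervals of length $2\varepsilon'$. Add up the estimates (3) and (4) over these intervals, and use Lemma~\ref{lem:tight} for the part outside $\Lambda_r$. Then let $\varepsilon\to0$, and finally $\kappa,r\to0$.
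\end{proof}

\begin{corollary}\label{cor:huber}
On every cone surface, the number of primitive closed geodesics that avoid $\Sigma$ and have length at most $T$ is asymptotic to $e^{T}/T$. Weighted by length, they equidistribute with respect to $\mu/V$.
\end{corollary}

\begin{proof}
Summing Theorem~\ref{thm:prime} over consecutive intervals and letting $\beta\to0$ gives
\begin{equation}\label{eq:chebyshev}
\sum_{\ell\le T}\ \sum_{\gamma\subseteq\Per_\ell}\int_\gamma f\,\dd t=\bigl(\bar f+o(1)\bigr)e^{T}.
\end{equation}
Small $\ell$ contribute only finitely many terms. Indeed, $\Per_\ell\subseteq\Per_{k\ell}$ for all odd $k$, and every orbit has length at least $b$.

Now take $\sigma=\mathrm{id}$. Then $\ell$ runs through the multiples of the length of $\gamma$. By \eqref{eq:chebyshev}, the proper multiples contribute $O(Te^{T/2})$. So \eqref{eq:chebyshev} remains true for the primitive geodesics alone, which is the equidistribution. The count follows from the case $f=1$ by partial summation.
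\end{proof}

\subsection{Saddle connections}

\begin{theorem}\label{thm:saddle}
For all $p,q\in\Sigma$, the number of saddle connections from $p$ to $q$ of length at most $T$ is asymptotic to
\[
\frac{\theta_p\,\theta_q}{4\pi\area(S)}\,e^{T}.
\]
\end{theorem}

\begin{proof}
Fix $r\in(0,\rho/4)$. A direction $\vartheta$ \emph{fails} at the infimum $t_0$ of the times $t\ge\rho/4$ at which $\gamma_\vartheta(t)$ has distance less than $re^{-t/2}$ from $\Sigma$. It is \emph{good} if there is no such time. A saddle connection of length $\ell$ is \emph{good} if neither its initial nor its terminal direction fails before time $\ell/2$.
\begin{enumerate}
\item \textbf{Most directions and most saddle connections are good.} Suppose that $\vartheta$ fails at $t_0$. Then $\gamma_\vartheta(t_0)$ has distance exactly $\delta=re^{-t_0/2}$ from a cone point. Develop the ray together with this cone point, and join the origin to the latter by a segment parametrised on $[0,t_0]$. At time $t\in(0,t_0)$, the segment is within distance $\delta t/t_0$ of the ray. This is less than the distance from $\gamma_\vartheta(t)$ to $\Sigma$. So the segment lifts to a saddle connection. Its length is at most $t_0+1$, and its direction is $\vartheta+O(\delta e^{-t_0})$.

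By Theorem~\ref{thm:growth}(b), the directions that fail in $[k,k+1)$ are therefore covered by $O(e^{k})$ intervals of length $O(re^{-3k/2})$. So the directions that are not good have measure $O(r)$. By Theorem~\ref{thm:growth}(b) again, the number of saddle connections with length in $[T,T+1]$ that are not good is at most
\[
C\sum_{0\le k\le T/2+1}e^{k}\bigl(re^{-3k/2}e^{T}+e^{T/8}\bigr)\le Cre^{T}+Ce^{5T/8}.
\]

\item \textbf{We thicken the two fans.} Put $R=\rho/2$ and let $\varepsilon$ be small compared with $r$. For $\vartheta\in\Theta_p$, let $v_\vartheta$ be the unit vector at the apex $p$ that leaves in direction $\vartheta$. For $\vartheta'\in\Theta_q$, let $v'_{\vartheta'}$ be the unit vector at $q$ that arrives along the ray $\vartheta'$. We read the following products in a development of the cone along the respective ray:
\[
E=\{v_\vartheta\,s_y\,a_{R+\tau}\},\qquad E'=\{v'_{\vartheta'}\,u_x\,a_{-R+\tau'}\},\qquad |x|,|y|,|\tau|,|\tau'|<\varepsilon .
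\]
These are subsets of $\Omega$. The parameters are Iwasawa coordinates on the cones, so they are determined by the vector, and $\mu(E)=2\varepsilon^2\theta_p$ and $\mu(E')=2\varepsilon^2\theta_q$. Let $E_r$ and $E'_r$ be the subsets on which $\vartheta$ and $\vartheta'$ are good. By (1), they have relative measure $1-O(r)$.

\item \textbf{Each saddle connection carries a family of trajectories from $E$ to $E'$.} Let $w\in E$ and $g_{T-2R}w\in E'$. In the development along the trajectory of $w$,
\[
v_\vartheta^{-1}v'_{\vartheta'}=s_y\,a_L\,u_{-x}
=e^{L/2}\begin{pmatrix}1-xy\zeta&y\zeta\\-x\zeta&\zeta\end{pmatrix},
\]
where $L=T+\tau-\tau'$ and $\zeta=e^{-L}$. Write this matrix as $k_\psi a_\ell k_{\psi'}$ with $\psi,\psi'$ small. The larger singular value of the matrix on the right and its singular vectors are analytic in $(x,y,\zeta)$ near $\zeta=0$. We find
\[
\ell=L+O(\zeta),\qquad\psi=2x\zeta+O(\zeta^2),\qquad\psi'=2y\zeta+O(\zeta^2),
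\]
and these estimates may be differentiated. The segment between the two developed apices has length $\ell$ and initial direction $\vartheta+\psi$. At distance $t$ from its beginning, it is within
\begin{equation}\label{eq:close}
C\varepsilon(e^{-t}+e^{t-\ell})
\end{equation}
of the trajectory of $w$, provided that $T$ is large.

Conversely, fix a developed segment of length $\ell$. Given $(x,y,\tau)$, these relations determine $L$, $\vartheta$, $\vartheta'$, and $\tau'$. In the parameters $(x,y,\tau)$, the measure $\frac12\,\dd\vartheta\,\dd y\,\dd\tau$ becomes $(1+o(1))e^{-\ell}\,\dd x\,\dd y\,\dd\tau$. The condition $|\tau'|<\varepsilon$ restricts $\tau$ to an interval. So the family belonging to this segment has measure
\[
4\varepsilon^2e^{-\ell}\bigl(\chi(\ell-T)+o(1)\bigr),\qquad\chi(t)=(2\varepsilon-|t|)_{+},
\]
and it is empty if $|\ell-T|>3\varepsilon$. The errors $o(1)$ are uniform as $T\to\infty$. They remain $o(1)$ after summing over saddle connections, by Theorem~\ref{thm:growth}(b).

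\item \textbf{The families lift to the surface.} If the segment is a good saddle connection, then \eqref{eq:close} and Lemma~\ref{lem:shadow} show that its whole family consists of trajectories from $E$ to $E'$. The vector $w$ determines all the parameters and hence the direction $\vartheta+\psi$. So different saddle connections have disjoint families.

Conversely, let $w\in E_r$ and $g_{T-2R}w\in E'_r$. By Lemma~\ref{lem:shadow}, the trajectory of $w$ follows the good ray $\vartheta$ in forward time and the good ray $\vartheta'$ in backward time. So it keeps a distance of at least $\frac14re^{-\min(t,\ell-t)/2}$ from $\Sigma$ for $\rho/4\le t\le\ell-\rho/4$. By \eqref{eq:close}, this part of the segment lifts to $S_0$. The two end pieces lift to radii of the cones. Thus $w$ belongs to the family of a saddle connection.
\end{enumerate}
We apply Theorem~\ref{thm:mixing} to $E,E'$ and to $E_r,E'_r$. With sums over the saddle connections from $p$ to $q$, steps (2) to (4) give
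\begin{align*}
\limsup_{T\to\infty}\sum_{\text{good}}e^{-\ell}\chi(\ell-T)&\le\varepsilon^2\theta_p\theta_q/V,\\
\liminf_{T\to\infty}\sum_{\text{all}}e^{-\ell}\chi(\ell-T)&\ge(1-Cr)\,\varepsilon^2\theta_p\theta_q/V .
\end{align*}
The translates of $\chi$ by multiples of $2\varepsilon$ add up to the constant $2\varepsilon$. Use them to approximate an interval $[T,T+\beta)$ with $\beta\le1$ from outside and from inside, and use (1) for the saddle connections that are not good. Letting $\varepsilon\to0$ and then $r\to0$, we obtain
\[
\lim_{T\to\infty}\sum_{T\le\ell<T+\beta}e^{-\ell}=\frac{\beta\,\theta_p\theta_q}{4V}.
\]
Since $V=\pi\area(S)$, the theorem follows by summing over consecutive intervals and letting $\beta\to0$.
\end{proof}

\subsection{Billiards}

We return to polygons. Periodic orbits and generalised diagonals are oriented. Periodic orbits avoid the vertices, and generalised diagonals meet them only at their ends.

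\begin{theorem}\label{thm:polygon}
Let $\Pi$ be a compact polygon in $\HH$.
\begin{enumerate}
\item[(a)] The number of primitive periodic billiard orbits of length at most $T$ is asymptotic to $e^{T}/T$. Asymptotically, half of them have an even number of reflections. Weighted by length, each half equidistributes with respect to the Liouville measure.
\item[(b)] The number of generalised diagonals of length at most $T$ from a vertex of angle $\alpha$ to a vertex of angle $\alpha'$ is asymptotic to $\alpha\alpha'e^{T}/(4\pi\area(\Pi))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be the double of $\Pi$, and let $\iota$ exchange the two copies. The billiard flow is the quotient of the geodesic flow by $\iota$.

(a) Consider a primitive periodic orbit of length $\ell_0$ with $n$ reflections. It does not run along a side, so its preimage in $\Omega$ has total length $2\ell_0$. For $k\ge1$, this preimage lies in $\Per_{k\ell_0}$ for $\sigma=\mathrm{id}$ if $kn$ is even, and for $\sigma=\iota$ if $kn$ is odd. All pairs $(\gamma,\ell)$ arise in this way.

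Apply \eqref{eq:chebyshev} for both choices of $\sigma$ and for $\iota$-invariant functions $f$. The terms with $k\ge2$ contribute $O(Te^{T/2})$. So the orbits of each parity equidistribute, and their lengths $\ell_0\le T$ add up to $(\frac12+o(1))e^{T}$. By partial summation, their number is asymptotic to $e^{T}/(2T)$.

(b) Apart from the sides, every generalised diagonal has exactly two lifts. Apply Theorem~\ref{thm:saddle} with the cone angles $2\alpha$ and $2\alpha'$ and with $\area(S)=2\area(\Pi)$, and divide by two.
\end{proof}

\subsection{An example}

Let $\Pi$ be a triangle with angle sum $s<\pi$. Its area is $\pi-s$. By Theorem~\ref{thm:polygon}, the total number of generalised diagonals of length at most $T$ is asymptotic to
\[
\frac{s^2}{4\pi(\pi-s)}\,e^{T}.
\]
So it depends, to first order, on the angle sum alone. For a reflection triangle, this agrees with the lattice point count. A ball of radius $T$ contains about $\pi e^{T}/\area(\Pi)$ tiles, and the stabiliser of a vertex of angle $\alpha$ has order $2\pi/\alpha$.

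\begin{remark}
The trace formula gives exponentially small relative errors for reflection polygons. Our proof gives no error term, because Theorem~\ref{thm:mixing} comes without a rate.
\end{remark}

\end{document}
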